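\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tors}{\mathrm{tors}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A Mehta--Ramanathan theorem for movable curve classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

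\begin{abstract}
Let $X$ be a smooth complex projective variety and let $\alpha$ be an integral class in the interior of the movable cone of curves. We prove that an $\alpha$-stable sheaf is stable along a dominant family of irreducible curves of class $m\alpha$, for every sufficiently large $m$. We also prove that $\alpha$ is the pushforward of a single complete intersection of ample $\mathbb{Q}$-divisors on a birational model. Thus, on the interior of the cone, the description of movable classes by Boucksom, Demailly, P\u{a}un and Peternell requires neither sums nor limits. As an application, bounded moduli spaces of $\alpha$-stable vector bundles are quasi-projective.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n \geq 2$. Every class $\alpha$ in the movable cone of curves $\Mov(X)$ defines a slope $\mu_{\alpha}(\EE) = c_{1}(\EE) \cdot \alpha / \rk(\EE)$ on torsion-free sheaves. The resulting notion of stability was introduced in \cite{CP11} and developed in \cite{GKP16}, and it is now a standard tool in birational geometry. When $\alpha = H^{n-1}$ for an ample divisor $H$, the theorem of Mehta and Ramanathan \cite{MR84} shows that stability can be tested on curves whose class is a multiple of $\alpha$.

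This reduction to curves has been missing for general movable classes, for two reasons. First, one cannot restrict to an arbitrary dominant family: a stable tangent bundle of a K3 surface can be unstable along such a family (see \cite[Section 7]{BDPP13} and \cite[Section 3]{RT}). Second, it is not clear that there are any irreducible curves on the ray spanned by $\alpha$. Restriction theorems are known for certain special classes and linear systems \cite{GKP16}, \cite{Graf}, \cite{RT}.

Our goal is to prove a restriction theorem for stable sheaves that holds on the entire interior $\Mov^{\circ}(X)$ of the movable cone. The curves that we construct may be singular, so we use the following conventions.

\begin{definition}
A \emph{dominant family of class $\beta$} is a smooth projective family of connected curves $\mathcal{C} \to T$ over a variety $T$, together with a dominant morphism $\mathcal{C} \to X$ that maps each fiber birationally onto a curve of numerical class $\beta$. If $f: C \to X$ is a general member and $\EE$ is a torsion-free sheaf on $X$, we write $\EE_{C} = f^{*}\EE/\tors$.
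\end{definition}

Let $N_{1}(X)_{\mathbb{Z}}$ be the lattice of numerical classes of $1$-cycles with integer coefficients.

\begin{theorem} \label{theo:main}
Let $\alpha \in \Mov^{\circ}(X)$ be a real class and let $\EE$ be an $\alpha$-stable torsion-free sheaf. There is an open cone $\mathcal{U}$ containing $\alpha$ with the following property. For all but finitely many $\beta \in \mathcal{U} \cap N_{1}(X)_{\mathbb{Z}}$ there is a dominant family of class $\beta$ such that $\EE_{C}$ is stable for a general member $C$.
\end{theorem}

There is no divisibility condition on $\beta$. For vector bundles we obtain a characterization of stability.

\begin{corollary} \label{coro:criterion}
Let $\alpha \in \Mov^{\circ}(X) \cap N_{1}(X)_{\mathbb{Z}}$ and let $\EE$ be a vector bundle. Then $\EE$ is $\alpha$-stable if and only if for some $m > 0$ (equivalently, for all $m \gg 0$) it is stable on a general member of some dominant family of class $m\alpha$.
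\end{corollary}

\begin{remark}
The theorem does not extend to the boundary of $\Mov(X)$, even for classes that are represented by dominant families; see Example \ref{exam:boundary}.
\end{remark}

We can also recover the Harder--Narasimhan slopes of an arbitrary sheaf from curves. If $\EE$ has rank $r$, write $\mu_{\alpha,1}(\EE) \geq \dots \geq \mu_{\alpha,r}(\EE)$ for the slopes of its Harder--Narasimhan factors, each repeated according to its rank. On a curve we omit the class from the notation.

\begin{theorem} \label{theo:hn}
Let $\alpha \in \Mov^{\circ}(X) \cap N_{1}(X)_{\mathbb{Z}}$, let $\EE$ be a torsion-free sheaf, and fix $\epsilon > 0$. For every $m \gg 0$ there is a dominant family of class $m\alpha$ whose general member $C$ satisfies
\begin{equation*}
\left| \tfrac{1}{m} \mu_{j}(\EE_{C}) - \mu_{\alpha,j}(\EE) \right| \leq \epsilon \qquad \text{for all } j.
\end{equation*}
If the Harder--Narasimhan filtration of $\EE$ has a refinement whose quotients are locally free and $\alpha$-stable with non-increasing slopes, then one can take $\epsilon = 0$.
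\end{theorem}

We do not prove that one can take $\epsilon = 0$ for every strictly semistable sheaf. Remark \ref{rema:semistable} explains what else this would require.

\subsection{Movable classes as complete intersections}

A curve class is \emph{strongly movable} if it has the form $\pi_{*}(A_{1} \cdots A_{n-1})$, where $\pi: X' \to X$ is birational and the $A_{i}$ are ample. By \cite[Theorem 2.2]{BDPP13}, every movable class is a limit of positive combinations of strongly movable classes. Lehmann and Xiao \cite[Theorem 1.10]{LX19} showed that every class in $\Mov^{\circ}(X)$ is a positive product $\langle L^{n-1} \rangle$, and so is a limit of single strongly movable classes. Recently Wu \cite{Wu26} proved that movable classes are also limits of rescaled classes of smooth curves with ample normal bundle. All of these are approximation results. We show that on the interior of the cone no limit is needed.

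\begin{theorem} \label{theo:ci}
Let $\alpha \in N_{1}(X)$.
\begin{enumerate}
\item We have $\alpha \in \Mov^{\circ}(X)$ if and only if $\alpha = \pi_{*}(A^{n-1})$ for a birational morphism $\pi: X' \to X$ from a smooth projective variety and an ample $\mathbb{R}$-divisor $A$ on $X'$.
\item If $\alpha \in \Mov^{\circ}(X)$ is rational, then $\alpha = \pi_{*}(D \cdot B^{n-2})$ for such a morphism and ample $\mathbb{Q}$-divisors $D,B$ on $X'$.
\end{enumerate}
\end{theorem}

\subsection{Moduli spaces}

Greb and Toma \cite{GT17} proposed movable curve classes as the natural polarizations for moduli of sheaves in higher dimension, and constructed moduli spaces for complete intersections of ample divisors. Our methods give the following statement for arbitrary interior classes.

\begin{theorem} \label{theo:moduli}
Let $\alpha \in \Mov^{\circ}(X)$ be a real class. Let $M$ be a locally closed subspace of finite type of the algebraic space of simple vector bundles on $X$. If every closed point of $M$ is $\alpha$-stable, then $M$ is a quasi-projective scheme.
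\end{theorem}

\subsection{Strategy}

Following Xiao \cite{Xiao17} and Lehmann--Xiao \cite{LX19}, we consider ample classes $A$ on birational models that almost minimize $\alpha \cdot \pi_{*}A$ for a fixed volume. A perturbation argument of the kind used in \cite{BDPP13} and \cite{BFJ09} shows that $A^{n-1}$ and $\alpha$ have almost the same degree on every divisor without fixed components. The relative error does not depend on the divisor or on the model. We choose $A$ continuously as the curve class varies in a ball, and Brouwer's fixed point theorem then makes $\pi_{*}(A^{n-1})$ equal to $\alpha$.

Subsheaves of a vector bundle are controlled by their Pl\"ucker coordinates, which have no fixed components. The same estimate therefore shows that stability persists on the model. Finally, we cut down to a surface that contains generators of $N_{1}(X)_{\mathbb{Z}}$ and use Bogomolov's method to restrict to curves on this surface.

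\section{Preliminaries}

We work over $\mathbb{C}$. For a smooth projective variety $Y$, the symbols $N^{1}(Y)$ and $N_{1}(Y)$ denote the real vector spaces of numerical classes of divisors and curves, and $\| \cdot \|$ denotes any fixed norm on them. The cone $\Mov(Y)$ is the dual of the pseudo-effective cone of divisors. If $\gamma \in \Mov^{\circ}(Y)$, then the pseudo-effective classes of $\gamma$-degree at most a given constant form a compact set. A product of $\dim(Y)-1$ ample classes lies in $\Mov^{\circ}(Y)$.

A \emph{model} of $X$ is a birational morphism $\pi: X' \to X$ from a smooth projective variety. For $\beta \in N_{1}(X)$ and $D \in N^{1}(X')$ we write
\begin{equation*}
\beta \cdot D := \beta \cdot \pi_{*}D.
\end{equation*}
This number does not change when $D$ is pulled back to a higher model, and we will often omit pullbacks from the notation.

\subsection{Volumes} \label{sect:volumes}

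The volume is a continuous function on $N^{1}$. It does not decrease upon adding a pseudo-effective class or pushing forward from a model. We will use the following three facts; see \cite[Theorem 11.4.4, Corollary 1.6.3, Theorem 2.2.15]{Lazarsfeld04}. The last two extend to real classes by continuity.
\begin{enumerate}
\item (Fujita approximation.) If $D$ is a big $\mathbb{Q}$-divisor on $X$ and $\eta > 0$, then there is an ample $\mathbb{Q}$-divisor $A$ on a model such that $D - A$ is pseudo-effective and $A^{n} > \vol(D) - \eta$.
\item (Khovanskii--Teissier.) The function $A \mapsto (A^{n})^{1/n}$ is concave on the nef cone.
\item (Siu's inequality.) If $A,N$ are nef, then $\vol(A-N) \geq A^{n} - nA^{n-1} \cdot N$.
\end{enumerate}

\subsection{Stability}

We refer to \cite[Section 2]{GKP16} for the existence of Harder--Narasimhan and Jordan--H\"older filtrations with respect to movable classes.

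\begin{definition}
Let $\GG$ be a torsion-free sheaf on $Y$ and let $\gamma \in \Mov(Y)$. The \emph{stability gap} of $\GG$ is
\begin{equation*}
\delta_{\gamma}(\GG) = \inf \left\{ \mu_{\gamma}(\GG) - \mu_{\gamma}(\FF) \, : \, \FF \subset \GG, \ 0 < \rk(\FF) < \rk(\GG) \right\}.
\end{equation*}
It is $+\infty$ when $\GG$ has rank one.
\end{definition}

The next lemma is a form of the openness of stability proved in \cite[Section 3]{GKP16}.

\begin{lemma} \label{lemm:gap}
Suppose that $\GG$ is stable with respect to $\gamma \in \Mov^{\circ}(Y)$. Then $\delta_{\gamma'}(\GG)$ is bounded below by a positive constant for all $\gamma'$ in a neighborhood of $\gamma$.
\end{lemma}

\begin{proof}
We may assume $\rk(\GG) \geq 2$. Embed $\GG$ in $\OO_{Y}(H)^{\oplus q}$ for some divisor $H$. If $\FF \subset \GG$ has rank $k > 0$, then some projection $\FF \to \OO_{Y}(H)^{\oplus k}$ is injective, so the integral class $kH - c_{1}(\FF)$ is effective. Only finitely many such classes have $\gamma$-degree below a given bound. Thus the infimum defining $\delta_{\gamma}(\GG)$ is attained and is positive.

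Fix $0 < \theta < 1$. For $\gamma'$ near $\gamma$ the classes $\theta\gamma \pm (\gamma' - \gamma)$ are movable, so the $\gamma'$-degree of any effective class lies between $1-\theta$ and $1+\theta$ times its $\gamma$-degree. Set $u = \gamma \cdot H - \mu_{\gamma}(\GG)$. Applying this to $H - c_{1}(\FF)/\rk(\FF)$ and to $H - c_{1}(\GG)/\rk(\GG)$ gives
\begin{equation*}
\delta_{\gamma'}(\GG) \geq (1-\theta)(u + \delta_{\gamma}(\GG)) - (1+\theta)u.
\end{equation*}
The right side is positive for small $\theta$.
\end{proof}

The discriminant of a rank $r$ sheaf is $\Delta = c_{1}^{2} - 2r\ch_{2}$. We need the Bogomolov inequality in the following form.

\begin{theorem}[{\cite[Section 4]{Miyaoka87}, \cite[Theorem 3.2]{Langer04}}] \label{theo:bogomolov}
Let $Y$ be a smooth projective variety of dimension $d \geq 2$ and let $D_{1},\ldots,D_{d-1}$ be ample $\mathbb{Q}$-divisors. If a torsion-free sheaf $\GG$ is semistable with respect to $D_{1} \cdots D_{d-1}$, then $\Delta(\GG) \cdot D_{2} \cdots D_{d-1} \geq 0$.
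\end{theorem}

\section{Complete intersections on birational models}

In this section we prove Theorem \ref{theo:ci}. For the applications to stability we also need to control the complete intersection class on the model itself, in the following sense.

\begin{definition} \label{defi:close}
Let $\alpha \in \Mov^{\circ}(X)$, let $X'$ be a model, and let $\epsilon > 0$. A class $\gamma \in \Mov^{\circ}(X')$ is \emph{$\epsilon$-close to $\alpha$} if
\begin{equation*}
| \gamma \cdot P - \alpha \cdot P | \leq \epsilon \, (\alpha \cdot P)
\end{equation*}
for every divisor $P$ on $X'$ such that $|P|$ is non-empty and has no fixed component.
\end{definition}

\begin{proposition} \label{prop:close}
Let $\alpha \in \Mov^{\circ}(X)$ and let $0 < \epsilon < 1$. There is a model $X_{1}$ such that every model $\pi: X' \to X$ dominating $X_{1}$ carries an ample $\mathbb{R}$-divisor $A$ for which $\pi_{*}(A^{n-1}) = \alpha$ and $A^{n-1}$ is $\epsilon$-close to $\alpha$.
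\end{proposition}

\subsection{Almost extremal divisors}

As in \cite{Xiao17} and \cite{LX19}, for $\beta \in \Mov^{\circ}(X)$ we set
\begin{equation*}
\lambda(\beta) = \inf_{D} \frac{\beta \cdot D}{\vol(D)^{1/n}}, \qquad \qquad v(\beta) = \lambda(\beta)^{n/(n-1)},
\end{equation*}
where $D$ runs over the big classes on $X$. Fix an ample divisor $H$. By compactness there is a constant $c$, depending on $\beta$, such that $c(\beta \cdot D)H - D$ is pseudo-effective for every big $D$. Hence $\lambda(\beta) > 0$. The function $\lambda$ is an infimum of linear functions, so it is concave and therefore continuous on $\Mov^{\circ}(X)$.

Since pushforward does not decrease volumes, every big class $D$ on any model satisfies
\begin{equation} \label{eq:volume}
\frac{\vol(D)}{v(\beta)} \leq \left( \frac{\beta \cdot D}{v(\beta)} \right)^{n}.
\end{equation}
We say that a nef class $A$ on a model is \emph{$\eta$-extremal for $\beta$} if
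\begin{equation*}
A^{n} = v(\beta) \qquad \text{and} \qquad \beta \cdot A \leq (1+\eta) v(\beta).
\end{equation*}

\begin{lemma} \label{lemm:extremal}
For every $\epsilon > 0$ there is an $\eta > 0$, depending only on $\epsilon$ and $n$, with the following property. Suppose that $A$ is a class on a model $X'$ which is $\eta$-extremal for $\beta$. Then
\begin{equation*}
| A^{n-1} \cdot P - \beta \cdot P | \leq \epsilon \, (\beta \cdot P)
\end{equation*}
whenever $P$ is a divisor on $X'$ such that $|P|$ is non-empty and has no fixed component.
\end{lemma}

\begin{proof}
Let $\rho: X'' \to X'$ resolve the base ideal of $|P|$ and let $N$ be the moving part of $|\rho^{*}P|$. Then $N$ is nef and $\rho_{*}N = P$. Put $v = v(\beta)$ and
\begin{equation*}
x = \frac{A^{n-1} \cdot N}{v} = \frac{A^{n-1} \cdot P}{v}, \qquad \qquad y = \frac{\beta \cdot N}{v} = \frac{\beta \cdot P}{v}.
\end{equation*}
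Both numbers are non-negative. For $t > 0$ we have $(A+tN)^{n} \geq A^{n} + ntA^{n-1} \cdot N$, so \eqref{eq:volume} gives
\begin{equation*}
1 + ntx \leq (1 + \eta + ty)^{n}.
\end{equation*}
If $y = 0$, then letting $t \to \infty$ shows that $x = 0$ and we are done. Otherwise we rescale $N$ so that $y = 1$.

We claim that for $0 < t \leq 1$ we also have
\begin{equation*}
1 - ntx \leq (1 + \eta - t)^{n}.
\end{equation*}
This is clear if the left side is not positive. If it is positive, then Siu's inequality shows that $A - tN$ is big with volume at least $v(1-ntx)$, and the claim follows from \eqref{eq:volume}.

Assume $\eta \leq 1$ and take $t = \sqrt{\eta}$. We obtain
\begin{equation*}
\frac{1 - (1+\eta-\sqrt{\eta})^{n}}{n\sqrt{\eta}} \leq x \leq \frac{(1+\eta+\sqrt{\eta})^{n} - 1}{n\sqrt{\eta}}.
\end{equation*}
Both bounds tend to $1$ as $\eta \to 0$.
\end{proof}

We next choose almost extremal divisors continuously.

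\begin{lemma} \label{lemm:continuous}
Let $K \subset \Mov^{\circ}(X)$ be compact and let $\eta > 0$. There is a model $X_{1}$ such that for every model $X'$ dominating $X_{1}$ there is a continuous map $A: K \to N^{1}(X')$ with $A(\beta)$ ample and $\eta$-extremal for $\beta$ for every $\beta \in K$.
\end{lemma}

\begin{proof}
The infimum defining $\lambda$ may be taken over rational classes. By Fujita approximation and rescaling, for each point $\beta \in K$ there is an ample class of volume $1$ on some model whose $\beta$-degree is less than $(1+\eta)\lambda(\beta)$. By continuity of $\lambda$, the same ample class satisfies this inequality at all nearby points. We obtain a finite open cover $\{U_{i}\}$ of $K$ and nef classes $A_{i}$ on a common model $X_{1}$ such that
\begin{equation*}
A_{i}^{n} = 1, \qquad \qquad \beta \cdot A_{i} < (1+\eta)\lambda(\beta) \quad \text{for all } \beta \in U_{i}.
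\end{equation*}
Let $\{\phi_{i}\}$ be a partition of unity subordinate to this cover. Given $X'$, fix an ample divisor $H'$ on it and set
\begin{equation*}
A'(\beta) = \tau H' + \sum_{i} \phi_{i}(\beta) A_{i}, \qquad \tau > 0.
\end{equation*}
This class is ample, and $A'(\beta)^{n} \geq 1$ by the Khovanskii--Teissier inequality. Since $K$ is compact, for sufficiently small $\tau$ we have $\beta \cdot A'(\beta) < (1+\eta)\lambda(\beta)$ on all of $K$.

Let $A(\beta)$ be the positive multiple of $A'(\beta)$ with volume $v(\beta)$. The scaling factor is continuous and is at most $v(\beta)^{1/n}$. Since $\lambda(\beta)v(\beta)^{1/n} = v(\beta)$, the class $A(\beta)$ is $\eta$-extremal.
\end{proof}

\subsection{The fixed point argument}

\begin{proof}[Proof of Proposition \ref{prop:close}:]
Choose a basis $\{H_{j}\}$ of $N^{1}(X)$ consisting of very ample divisors, and use the norm $\|\beta\| = \max_{j} |\beta \cdot H_{j}|$. Let $K \subset \Mov^{\circ}(X)$ be a closed ball with center $\alpha$ and radius $R > 0$. We take $R$ so small that the classes $\frac{\epsilon}{3}\alpha \pm (\beta - \alpha)$ are movable for every $\beta \in K$. Choose $0 < \epsilon' \leq \epsilon/3$ such that $\epsilon'\|\beta\| \leq R$ on $K$. Let $\eta$ be the constant that Lemma \ref{lemm:extremal} associates to $\epsilon'$, and let $X_{1}$ be the model given by Lemma \ref{lemm:continuous}.

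Suppose that $\pi: X' \to X$ dominates $X_{1}$. Using the map $A$ from Lemma \ref{lemm:continuous}, define
\begin{equation*}
\Phi: K \to N_{1}(X), \qquad \qquad \Phi(\beta) = \pi_{*}(A(\beta)^{n-1}).
\end{equation*}
Applying Lemma \ref{lemm:extremal} to the divisors $\pi^{*}H_{j}$ gives $\|\Phi(\beta) - \beta\| \leq \epsilon'\|\beta\| \leq R$. Thus
\begin{equation*}
\beta \mapsto \alpha + \beta - \Phi(\beta)
\end{equation*}
is a continuous map from $K$ to itself. By Brouwer's theorem it has a fixed point $\beta_{0}$, and then $\Phi(\beta_{0}) = \alpha$.

Set $A = A(\beta_{0})$. If $|P|$ is non-empty and has no fixed component, then $\pi_{*}P$ is an effective class, and so
\begin{align*}
| A^{n-1} \cdot P - \alpha \cdot P | & \leq | A^{n-1} \cdot P - \beta_{0} \cdot P | + | \beta_{0} \cdot P - \alpha \cdot P | \\
& \leq \tfrac{\epsilon}{3} \left( 1 + \tfrac{\epsilon}{3} \right) (\alpha \cdot P) + \tfrac{\epsilon}{3} (\alpha \cdot P) \leq \epsilon \, (\alpha \cdot P). \qedhere
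\end{align*}
\end{proof}

To pass from real to rational divisors we vary one factor at a time, as in \cite{GT17}.

\begin{lemma} \label{lemm:linearize}
Let $A$ be an ample $\mathbb{R}$-divisor on a model $X'$. There are an ample $\mathbb{Q}$-divisor $B$ and an ample $\mathbb{R}$-divisor $D$ such that $A^{n-1} = D \cdot B^{n-2}$ in $N_{1}(X')$.
\end{lemma}

\begin{proof}
By the Hodge index theorem, for any ample real class $B$ multiplication by $B^{n-2}$ is an isomorphism $N^{1}(X') \to N_{1}(X')$. The preimage $D$ of $A^{n-1}$ depends continuously on $B$, and it equals $A$ when $B = A$. So $D$ is ample for every rational $B$ sufficiently near $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:ci}:]
(1) The forward implication is part of Proposition \ref{prop:close}. Conversely, the pullback of a non-zero pseudo-effective class is non-zero and pseudo-effective, so it has positive degree against $A^{n-1}$. Thus $\pi_{*}(A^{n-1}) \in \Mov^{\circ}(X)$.

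(2) Write $\alpha = \pi_{*}(D \cdot B^{n-2})$ using (1) and Lemma \ref{lemm:linearize}. The classes $D'$ satisfying $\pi_{*}(D' \cdot B^{n-2}) = \alpha$ form an affine subspace of $N^{1}(X')$ that is defined over $\mathbb{Q}$. It contains the ample class $D$, so it also contains a rational ample class.
\end{proof}

\section{Stability on birational models}

The pullback of a sheaf to a model has subsheaves whose first Chern classes involve exceptional divisors. The next lemma shows that an $\epsilon$-close class controls all of these contributions at once.

\begin{lemma} \label{lemm:pullback}
Let $\alpha \in \Mov^{\circ}(X)$. Let $\VV$ be a vector bundle on a model $\pi_{0}: X_{0} \to X$ and set $\GG = \pi_{0*}\VV$. Choose a very ample divisor $H$ on $X_{0}$ such that $\VV^{\vee}(H)$ is globally generated, and put
\begin{equation*}
h = \alpha \cdot H, \qquad \qquad u = h - \mu_{\alpha}(\GG).
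\end{equation*}
Let $\pi: X' \to X$ be a model dominating $X_{0}$ and let $\VV'$ be the pullback of $\VV$. If $\gamma \in \Mov^{\circ}(X')$ is $\epsilon$-close to $\alpha$ with $\epsilon < 1$, then
\begin{equation*}
| \mu_{\gamma}(\VV') - \mu_{\alpha}(\GG) | \leq \epsilon (h+u) \qquad \text{and} \qquad \delta_{\gamma}(\VV') \geq (1-\epsilon) \delta_{\alpha}(\GG) - 2\epsilon u.
\end{equation*}
\end{lemma}

\begin{proof}
By our choice of $H$, the bundle $\VV'$ is a subbundle of $\OO_{X'}(H)^{\oplus q}$ for some $q$. Let $\FF' \subset \VV'$ be a saturated subsheaf of rank $k > 0$. Then $\FF'$ is a subbundle of $\OO_{X'}(H)^{\oplus q}$ outside a subset of codimension at least $2$. The $k \times k$ minors of this inclusion are therefore sections of $P = kH - c_{1}(\FF')$ with no common zero in codimension $1$.

Set $\FF = \pi_{*}\FF' \subset \GG$. Since $\pi$ is an isomorphism over the complement of a subset of $X$ of codimension at least $2$, we have $c_{1}(\FF) = \pi_{*}c_{1}(\FF')$. Write $h' = \gamma \cdot H$. Applying Definition \ref{defi:close} to $P$ and dividing by $k$ gives
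\begin{equation} \label{eq:plucker}
(1-\epsilon)(h - \mu_{\alpha}(\FF)) \leq h' - \mu_{\gamma}(\FF') \leq (1+\epsilon)(h - \mu_{\alpha}(\FF)).
\end{equation}
We also have $|h' - h| \leq \epsilon h$. The first assertion now follows from \eqref{eq:plucker} for $\FF' = \VV'$. If $k < \rk(\VV)$, then \eqref{eq:plucker} gives
\begin{equation*}
h' - \mu_{\gamma}(\FF') \geq (1-\epsilon)(u + \delta_{\alpha}(\GG)), \qquad \qquad h' - \mu_{\gamma}(\VV') \leq (1+\epsilon)u.
\end{equation*}
Subtracting proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:moduli}:]
We may assume that $M$ is connected, so that its members have the same rank and numerical Chern classes. Since they form a bounded family, there is one very ample divisor $H$ such that $\VV^{\vee}(H)$ is globally generated for every member $\VV$. For a rank $k$ subsheaf $\FF$ of any member, the integral class $kH - c_{1}(\FF)$ is effective. As in Lemma \ref{lemm:gap}, the slopes $\mu_{\alpha}(\FF)$ take only finitely many values above any given bound. Thus $\delta_{\alpha}(\VV)$ has a positive lower bound independent of $\VV$. By Lemma \ref{lemm:pullback} there is an $\epsilon \in (0,1/2)$ such that the pullbacks of all members are stable for every class that is $2\epsilon$-close to $\alpha$.

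Choose $\pi: X' \to X$ and $A$ as in Proposition \ref{prop:close}. If $B$ is a rational ample class sufficiently near $A$, then the classes $\frac{\epsilon}{2}A^{n-1} \pm (B^{n-1} - A^{n-1})$ are movable, so $B^{n-1}$ is $2\epsilon$-close to $\alpha$. Pullback therefore defines a morphism from $M$ to a moduli space of $B$-slope stable bundles on $X'$, which is quasi-projective by \cite[Theorem 4.3.4]{HL10}. This morphism is a monomorphism, because $(\pi \times \mathrm{id})_{*}\OO_{X' \times T} = \OO_{X \times T}$ for every scheme $T$, so that a family of bundles is recovered from its pullback. In particular it is separated and quasi-finite. By Zariski's Main Theorem for algebraic spaces it is quasi-affine, and so $M$ is a quasi-projective scheme.
\end{proof}

\section{Restriction to curves}

\subsection{Restriction to ample divisors}

We will need to restrict to special hypersurfaces, and to curves whose classes vary in an open cone. The following variant of the restriction theorems of Bogomolov and Langer covers both situations. Its proof follows theirs (\cite[Theorem 7.3.5]{HL10}, \cite[Theorem 5.2]{Langer04}), keeping track of the stability gap.

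\begin{lemma} \label{lemm:restrict}
Let $Y$ be a smooth projective variety of dimension $d \geq 2$, let $\Theta$ be a product of $d-2$ ample $\mathbb{Q}$-divisors, and let $W \subset Y$ be a smooth ample divisor. Let $\VV$ be a vector bundle of rank $r$ which is stable with respect to $\gamma = W \cdot \Theta$. If
\begin{equation*}
\min \left\{ r \, \delta_{\gamma}(\VV), \ W^{2} \cdot \Theta \right\} > \Delta(\VV) \cdot \Theta,
\end{equation*}
then $\VV|_{W}$ is stable with respect to $\Theta|_{W}$.
\end{lemma}

\begin{proof}
Write $w = W^{2} \cdot \Theta$, $\delta = \delta_{\gamma}(\VV)$, and $\mu = \mu_{\gamma}(\VV)$. Suppose that $\VV|_{W}$ has a torsion-free quotient $\mathcal{Q}$ of rank $s$, with $0 < s < r$, whose slope is at most $\mu$. Let $\GG$ be the kernel of $\VV \to i_{*}\mathcal{Q}$, where $i$ is the inclusion of $W$. We have $c_{1}(i_{*}\mathcal{Q}) = sW$ and $\ch_{2}(i_{*}\mathcal{Q}) = i_{*}c_{1}(\mathcal{Q}) - sW^{2}/2$. Hence $\GG$ has slope $\nu = \mu - sw/r$, and
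\begin{equation} \label{eq:upper}
\Delta(\GG) \cdot \Theta = \Delta(\VV) \cdot \Theta - s(r-s)w + 2rs(\mu(\mathcal{Q}) - \mu) \leq \Delta(\VV) \cdot \Theta - s(r-s)w.
\end{equation}
The right side is negative, so $\GG$ is not $\gamma$-semistable by Theorem \ref{theo:bogomolov}.

Let $\GG_{1},\ldots,\GG_{\ell}$ be the Harder--Narasimhan factors of $\GG$, with ranks $r_{j}$ and slopes $\nu_{1} > \dots > \nu_{\ell}$. Set $\xi_{j} = c_{1}(\GG_{j})/r_{j} - c_{1}(\GG)/r$. Then
\begin{equation*}
\Delta(\GG) = r \sum_{j} \frac{\Delta(\GG_{j})}{r_{j}} - r \sum_{j} r_{j} \xi_{j}^{2}.
\end{equation*}
The Hodge index theorem gives $w \, (\xi_{j}^{2} \cdot \Theta) \leq (\nu_{j} - \nu)^{2}$. Together with Theorem \ref{theo:bogomolov}, this shows that
\begin{equation*}
w \, (\Delta(\GG) \cdot \Theta) \geq -r \sum_{j} r_{j}(\nu_{j} - \nu)^{2} \geq -r^{2}(\nu_{1} - \nu)(\nu - \nu_{\ell}),
\end{equation*}
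where the last step is the inequality $\sum_{j} r_{j}(\nu_{1} - \nu_{j})(\nu_{j} - \nu_{\ell}) \geq 0$.

Since $\GG_{1} \subset \VV$ has rank less than $r$, we have $\nu_{1} \leq \mu - \delta$. The stable bundle $\VV(-W) \subset \GG$ maps to $\GG_{\ell}$ generically surjectively, so $\nu_{\ell} \geq \mu - w$. Substituting these bounds yields
\begin{equation*}
\Delta(\GG) \cdot \Theta \geq -(sw - r\delta)(r-s).
\end{equation*}
Comparing with \eqref{eq:upper}, we find that $\Delta(\VV) \cdot \Theta \geq r(r-s)\delta \geq r\delta$. This contradicts the hypothesis.
\end{proof}

\subsection{Curves of prescribed class}

The following proposition implies both Theorem \ref{theo:main} and Theorem \ref{theo:hn}. Note that a general member of a dominant family lifts uniquely to any given model.

\begin{proposition} \label{prop:curves}
Let $\alpha \in \Mov^{\circ}(X)$ and let $\epsilon > 0$. Let $\VV_{1},\ldots,\VV_{\ell}$ be vector bundles on a model $\pi_{0}: X_{0} \to X$ such that each $\GG_{i} = \pi_{0*}\VV_{i}$ is $\alpha$-stable. There is an open cone $\mathcal{U}$ containing $\alpha$ such that for all but finitely many $\beta \in \mathcal{U} \cap N_{1}(X)_{\mathbb{Z}}$ there is a dominant family of class $\beta$ with the following property. If $f: C \to X_{0}$ is the lift of a general member, then for every $i$ the bundle $f^{*}\VV_{i}$ is stable and
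\begin{equation} \label{eq:slopes}
| \mu(f^{*}\VV_{i}) - \mu_{\beta}(\GG_{i}) | \leq \epsilon \|\beta\|.
\end{equation}
\end{proposition}

\begin{proof}
We use the same symbol for $\VV_{i}$ and its pullbacks.

\medskip

\textbf{Step 1: choosing a model.} By Lemmas \ref{lemm:gap} and \ref{lemm:pullback} there is an $\epsilon' \in (0,1)$ with the following property. If $\gamma$ is a class on a model dominating $X_{0}$ which is $\epsilon'$-close to $\alpha$, then every $\VV_{i}$ is $\gamma$-stable and
\begin{equation} \label{eq:atalpha}
| \mu_{\gamma}(\VV_{i}) - \mu_{\alpha}(\GG_{i}) | < \epsilon \|\alpha\|.
\end{equation}
Let $X_{1}$ be the model that Proposition \ref{prop:close} associates to $\alpha$ and $\epsilon'$, and let $\pi_{2}: X_{2} \to X$ dominate both $X_{0}$ and $X_{1}$. Since $\pi_{2*}\pi_{2}^{*}$ is the identity on Chow groups, there are finitely many irreducible curves on $X_{2}$ whose pushforwards generate $N_{1}(X)_{\mathbb{Z}}$. After blowing up points we obtain a model $\pi: X' \to X$ on which their strict transforms are smooth and disjoint. Let $\Gamma \subset X'$ be their union.

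By Proposition \ref{prop:close} and Lemma \ref{lemm:linearize}, there are an ample $\mathbb{Q}$-divisor $B$ and an ample $\mathbb{R}$-divisor $D$ on $X'$ such that $\gamma = D \cdot B^{n-2}$ is $\epsilon'$-close to $\alpha$ and $\pi_{*}\gamma = \alpha$.

\medskip

\textbf{Step 2: choosing a point.} Consider all morphisms $f: C \to X'$ from smooth connected projective curves such that $\pi \circ f$ is birational onto its image and every $f^{*}\VV_{i}$ is stable. These conditions are constructible in families. Thus such morphisms are the members of countably many families with irreducible bases, and the numerical class $f_{*}C$ is constant in each family. The families that do not dominate $X'$ are contained in a countable union of proper closed subsets. Choose a point $x \in X' \setminus \Gamma$ outside this union and outside the exceptional locus of $\pi$.

Any morphism as above whose image contains $x$ belongs to a dominant family. It therefore suffices to find, for each $\beta$ in question, one smooth connected curve $C \subset X'$ through $x$ such that $\pi_{*}C = \beta$, the bundles $\VV_{i}|_{C}$ are stable, and \eqref{eq:slopes} holds.

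\medskip

\textbf{Step 3: cutting down to a surface.} By Lemma \ref{lemm:gap} we can write $D$ as a convex combination of finitely many ample $\mathbb{Q}$-divisors $D_{j}$ such that every $\VV_{i}$ is stable with respect to every $D_{j} \cdot B^{n-2}$.

Suppose that $n \geq 3$. For $a$ sufficiently large and divisible the sheaf $\mathcal{I}_{\Gamma \cup \{x\}}(aB)$ is globally generated. A general section defines a divisor $W$ which is smooth away from $\Gamma \cup \{x\}$ by Bertini's theorem. It is also smooth along $\Gamma \cup \{x\}$. Indeed, on each component of this set the twisted conormal bundle is globally generated and has rank greater than the dimension of the component, so its general section vanishes nowhere.

We apply Lemma \ref{lemm:restrict} to $W$ with $\Theta = D_{j} \cdot B^{n-3}$. The stability gap is proportional to $a$ and $W^{2} \cdot \Theta$ is proportional to $a^{2}$, so the hypothesis holds for large $a$. Thus every $\VV_{i}|_{W}$ is stable with respect to every $(D_{j} \cdot B^{n-3})|_{W}$.

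Repeating this construction, we obtain a smooth connected surface $S \subset X'$ containing $\Gamma \cup \{x\}$, whose class is a positive multiple of $B^{n-2}$, such that every $\VV_{i}|_{S}$ is stable with respect to every $D_{j}|_{S}$. (When $n = 2$ we take $S = X'$.) By linearity of slopes, each $\VV_{i}|_{S}$ is stable with respect to $D|_{S}$. Let $P$ be the positive multiple of $D|_{S}$ whose pushforward to $X'$ is $\gamma$.

\medskip

\textbf{Step 4: curves on the surface.} By Lemma \ref{lemm:gap} there is a closed ball $\Omega$ around $P$, contained in the ample cone of $S$, on which the stability gaps of the $\VV_{i}|_{S}$ have a positive lower bound. Let $c$ be a divisor on $S$ whose class lies in the cone over $\Omega$. As $\|c\| \to \infty$, the numbers $c^{2}$ and $\delta_{c}(\VV_{i}|_{S})$ tend to infinity uniformly. Furthermore, if $H_{S}$ is a fixed very ample divisor then $c - K_{S} - 4H_{S}$ is nef once $\|c\|$ is large, and so $c$ is very ample by \cite[Example 1.8.23]{Lazarsfeld04}. Hence for large $\|c\|$ there is a smooth connected curve $C \in |c|$ through $x$, and every $\VV_{i}|_{C}$ is stable by Lemma \ref{lemm:restrict}.

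It remains to prescribe the class of $C$ in $X$. Let $\varphi: N^{1}(S) \to N_{1}(X)$ be the pushforward. We have $\varphi(P) = \alpha$. Since $\Gamma \subset S$, the map $\varphi$ takes the lattice $N^{1}(S)_{\mathbb{Z}}$ onto $N_{1}(X)_{\mathbb{Z}}$. Choose a real linear section $\sigma$ of $\varphi$ with $\sigma(\alpha) = P$. For $\beta \in N_{1}(X)_{\mathbb{Z}}$, the integral points of $\varphi^{-1}(\beta)$ form a translate of a fixed lattice of full rank in $\ker(\varphi)$. So there is a constant $R$ such that every $\beta \in N_{1}(X)_{\mathbb{Z}}$ has an integral preimage $c_{\beta}$ with
\begin{equation*}
\| c_{\beta} - \sigma(\beta) \| \leq R.
\end{equation*}

Let $\mathcal{U}$ be the cone over an open ball around $\alpha$. By \eqref{eq:atalpha}, we can take this ball so small that every $\beta$ in its closure satisfies
\begin{equation*}
\sigma(\beta) \in \operatorname{int}(\Omega) \qquad \text{and} \qquad | \mu_{\sigma(\beta)}(\VV_{i}|_{S}) - \mu_{\beta}(\GG_{i}) | < \epsilon \|\beta\| \quad \text{for all } i.
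\end{equation*}
The closure is compact and $c_{\beta} - \sigma(\beta)$ is bounded. Therefore, for every $\beta \in \mathcal{U} \cap N_{1}(X)_{\mathbb{Z}}$ of sufficiently large norm, the class $c_{\beta}$ has large norm, lies in the cone over $\Omega$, and satisfies $| \mu_{c_{\beta}}(\VV_{i}|_{S}) - \mu_{\beta}(\GG_{i}) | \leq \epsilon \|\beta\|$. This excludes only finitely many $\beta$. For the remaining ones, the curve of class $c_{\beta}$ constructed above has the properties required in Step 2.
\end{proof}

\subsection{Proofs of the restriction theorems}

\begin{proof}[Proof of Theorem \ref{theo:main}:]
Resolve the rational section of the Grassmannian of rank $\rk(\EE)$ quotients of $\EE$. We obtain a model $\pi_{0}: X_{0} \to X$ on which $\VV = \pi_{0}^{*}\EE/\tors$ is locally free. The sheaves $\pi_{0*}\VV$ and $\EE$ agree outside a subset of codimension at least $2$, so $\pi_{0*}\VV$ is $\alpha$-stable. If $f: C \to X_{0}$ is the lift of a general member of a dominant family, then $\EE_{C} = f^{*}\VV$. Now apply Proposition \ref{prop:curves}.
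\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:criterion}:]
If $\EE$ is $\alpha$-stable, then Theorem \ref{theo:main} applies to $\beta = m\alpha$ for all $m \gg 0$. Conversely, suppose that $\EE_{C}$ is stable for a general member of a dominant family of class $m\alpha$. Let $\FF \subset \EE$ have rank $k$ with $0 < k < \rk(\EE)$. The map $\det(\FF) \to \bigwedge^{k}\EE$ is non-zero on a general member $C$. Hence the subbundle of $\EE_{C}$ generically generated by $\FF$ has degree at least $m \, c_{1}(\FF) \cdot \alpha$, and it follows that $\mu_{\alpha}(\FF) < \mu_{\alpha}(\EE)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hn}:]
Refine the Harder--Narasimhan filtration to a filtration $0 = \EE_{0} \subset \dots \subset \EE_{\ell} = \EE$ whose quotients are torsion-free and $\alpha$-stable, with slopes $\nu_{1} \geq \dots \geq \nu_{\ell}$. Choose a model $X_{0}$ on which $\VV = \pi_{0}^{*}\EE/\tors$ is locally free. After resolving a rational section of a flag bundle, we may assume that the $\EE_{i}$ induce a filtration of $\VV$ by subbundles. Let $\VV_{i}$ be the successive quotients. Then $\pi_{0*}\VV_{i}$ agrees with $\EE_{i}/\EE_{i-1}$ outside a subset of codimension at least $2$.

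We apply Proposition \ref{prop:curves} with the constant $\epsilon/\|\alpha\|$. For $m \gg 0$ we obtain a dominant family of class $m\alpha$ such that $\EE_{C}$ has a filtration $0 = \mathcal{W}_{0} \subset \dots \subset \mathcal{W}_{\ell}$ whose $i$th quotient is stable, with slope within $m\epsilon$ of $m\nu_{i}$.

Suppose that $\rk(\mathcal{W}_{i-1}) < j \leq \rk(\mathcal{W}_{i})$, so that $\mu_{\alpha,j}(\EE) = \nu_{i}$. The subbundle $\mathcal{W}_{i}$ has rank at least $j$ and minimal slope at least $m(\nu_{i} - \epsilon)$. Thus $\mu_{j}(\EE_{C}) \geq m(\nu_{i} - \epsilon)$. The quotient $\EE_{C}/\mathcal{W}_{i-1}$ has rank at least $\rk(\EE) - j + 1$ and maximal slope at most $m(\nu_{i} + \epsilon)$. Thus $\mu_{j}(\EE_{C}) \leq m(\nu_{i} + \epsilon)$.

If the sheaves $\EE_{i}/\EE_{i-1}$ are locally free, then we can take $X_{0} = X$. In this case the $i$th quotient has slope exactly $m\nu_{i}$, and the same argument gives equality.
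\end{proof}

\subsection{Limits of the method}

We conclude by discussing the hypotheses in our results. A rational ray on the boundary of $\Mov(X)$ need not contain any curves, as in Mumford's example \cite[Example 1.5.2]{Lazarsfeld04}. The next example shows that Theorem \ref{theo:main} can fail on the boundary even when there are curves.

\begin{example} \label{exam:boundary}
Let $B' \to B$ be a connected \'etale double cover of smooth projective curves, with involution $\iota$. Let $p: B' \times B' \to X = B \times B'$ be the induced cover. Fix $b_{0} \in B'$, let $Z \subset B' \times B'$ be the diagonal, and set
\begin{equation*}
\EE = p_{*}\OO(Z - B' \times \{b_{0}\}).
\end{equation*}
Let $\alpha$ be the class of a fiber of $X \to B$. The restriction of $\EE$ to the fiber over the image of $b \in B'$ is $\OO(b - b_{0}) \oplus \OO(\iota b - b_{0})$. These summands are not isomorphic, since $B'$ has positive genus. A rank one subsheaf of $\EE$ with non-negative $\alpha$-degree would select one of the two summands on a general fiber, and so would define a rational section of $B' \to B$. Hence $\EE$ is $\alpha$-stable. However, every irreducible curve whose class is a multiple of $\alpha$ is a fiber, and $\EE$ is not stable on any fiber.
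\end{example}

\begin{remark} \label{rema:semistable}
Let $\Sigma \subset X$ be a closed subset of codimension at least $2$. The sheaf $\EE = \OO_{X} \oplus \mathcal{I}_{\Sigma}$ is semistable for every movable class, while $\EE_{C}$ is semistable exactly when $C$ avoids $\Sigma$. Thus a version of Theorem \ref{theo:hn} with $\epsilon = 0$ for all sheaves would require curves on the ray of $\alpha$ that avoid any given $\Sigma$. Our curves may meet $\Sigma$. For this sheaf Theorem \ref{theo:hn} shows only that the length of $f^{-1}(\Sigma)$ can be made an arbitrarily small fraction of the degree of the curve.
\end{remark}

\end{document}
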